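\documentclass[11pt]{amsproc}
\usepackage{amssymb}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\m{\mathfrak m}
\newcommand\A{\mathcal A}
\newcommand\PP{\mathcal P}
\newcommand\OO{\mathcal O}
\newcommand\eps{\varepsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\mf}{\operatorname{mf}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\coker}{\operatorname{coker}}

\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newtheorem{defn}[equation]{Definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newenvironment{pf}{\noindent\emph{Proof.}}{\hfill$\square$\\}

\title{\textbf{Stability conditions and the size of local matrix factorizations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

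\begin{document}

\begin{abstract} \noindent
Buchweitz, Greuel and Schreyer conjectured that the matrix factorizations of an
isolated hypersurface singularity have size exponential in its dimension. We
prove an exponential bound for every complex singularity of multiplicity 3 or 4
whose projectivised tangent cone is smooth. Neither the equation nor the
matrices are assumed to be homogeneous. In $n$ variables the size is at least
$\frac12\,3^{n/4}$ and $\frac12\,2^{n/4}$ respectively; the conjectured order
of growth is $2^{n/2}$.

The proof turns a factorization over a power series ring into an unbounded
periodic object in a category with a stability condition, and estimates its
mass per period. As an application we bound from below the total Betti number
of a space with a torus action, when the relations among its characteristic
classes include a system of parameters of degree at most 3.
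\end{abstract}

\maketitle

\section{Introduction}

This paper uses Bridgeland's stability conditions \cite{Br} to prove an
inequality in local commutative algebra. Let $f\in\C[[x_1,\ldots,x_n]]$ have
multiplicity $d=3$ or $4$, and suppose that the critical locus of its leading
form has codimension $c$ in $\C^n$. We show in Theorem \ref{main} that if
$\rho\times\rho$ matrices $\alpha,\beta$ vanishing at the origin satisfy
$\alpha\beta=\beta\alpha=f\cdot\mathrm{Id}$, then
\begin{equation} \label{bound}
2\rho\ \ge\ \big(2\sin(\pi/d)\big)^{\lceil c/2\rceil}.
\end{equation}
For $c=n$, Buchweitz, Greuel and Schreyer \cite{BGS} predict
$2\rho\ge2^{\lceil n/2\rceil}$, which is what (\ref{bound}) would say with
$d=2$. We do not prove their conjecture: we get $\sqrt3$ or $\sqrt2$ in place
of $2$, and nothing in multiplicity $5$ or more. What we establish for these
singularities is the exponential growth that it predicts. The earlier published
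bounds that we know of for arbitrary factorizations of them are linear in $n$.

After some background we set up the categories, and extend a stability
condition of \cite{ALT} to factorizations of infinite rank. The last two
sections bound one quantity from below and from above, which gives
(\ref{bound}), and deduce the application to torus actions.

\section{Algebra and physics background}

Put $A=\C[[x_1,\ldots,x_n]]$, with maximal ideal $\m$, and let
$0\ne f\in\m^2$. A \emph{reduced matrix factorization} of $f$ of size
$\rho\ge1$ is a pair of $\rho\times\rho$ matrices with entries in $\m$ such
that $\alpha\beta=\beta\alpha=f\cdot\mathrm{Id}$. By \cite{Ei} the cokernels of
the matrices $\alpha$ are exactly the nonzero maximal Cohen--Macaulay modules
over $A/f$ without free summands, and $\rho$ is their minimal number of
generators.

Any expression of $f$ as a sum of $k$ products of elements of $\m$ gives a
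Koszul factorization of size $2^{k-1}$. If the singularity is isolated then
$2k\ge n$, and the conjecture of \cite{BGS}, in the form discussed in
\cite{BW}, is that no factorization is smaller than this allows. It holds for
quadrics and simple singularities \cite{Kn}, and for forms which are generic
among those of given degree and strength, in the sense of \cite{Er}. For a
general isolated singularity, estimates for the codimension of determinantal
loci \cite{Bru} give a bound linear in $n$. More is known about Ulrich bundles,
which correspond to a homogeneous $f$ and a matrix $\alpha$ of linear forms.
There is a linear bound for their rank in \cite{LRT}, and divisibility
constraints on it are found in \cite{U1} and \cite{U2}; those of \cite{U2} are
exponential in the dimension for fixed degree.

Divisibility cannot work directly for an arbitrary factorization, for two
reasons. Its class in K-theory may vanish. And without a grading there is no
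obvious class to consider: rescaling the variables degenerates $f$ to its
leading form $W$, but it degenerates the matrices to their linear parts, whose
product is zero.

Physics suggests a remedy. A factorization is a boundary condition for a
Landau--Ginzburg model. The renormalisation group flow should carry it to a sum
of stable branes for the potential $W$, as proposed for graded factorizations
by Walcher \cite{Wa}. Boundary entropy decreases along such a flow \cite{AL},
\cite{FK}, so the total mass of these branes ought to be at most the number
$2\rho$ of free modules we began with. Each stable brane has a nonzero central
charge, even when the charges add up to zero, and an index formula makes this
charge highly divisible in $\Z[e^{2\pi i/d}]$. For $d=3,4$ that ring is a
lattice, so divisible elements are large.

None of this physics is used below. The flow is replaced by Harder--Narasimhan
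filtrations, and the decrease of entropy by semicontinuity in a family. The
stability conditions we need were conjectured by Toda \cite{To} and constructed
by Aravena, Liu and Tevelev \cite{ALT}; see also Wu \cite{Wu}. Those papers
pass from Fermat polynomials to other forms by taking linear sections, and
Li \cite{Li} likewise constructs stability conditions by restricting to
subvarieties. The underlying method of inducing t-structures is due to
Polishchuk \cite{Po}. We apply it to a nonlinear formal embedding, through a
Rees algebra.

\section{The categories}

From now on $d\in\{3,4\}$, and
$$
\zeta=e^{2\pi i/d},\qquad \delta=\tfrac12-\tfrac1d,\qquad
\eps=1-\zeta^{-1}=2\sin(\pi/d)\,e^{i\pi\delta}.
$$
The ring $\Z[\zeta]$ is a lattice in $\C$ whose nonzero elements have modulus
at least 1. The element $\eps$ is prime in it, and $\bar\eps/\eps$ is a unit.

Let $B$ be a $\Z$-graded commutative $\C$-algebra and $w\in B_d$. A
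\emph{factorization} $M$ of $w$ is a pair of graded $B$-modules, of any size,
with maps $M_1\to M_0\to M_1(d)$ of degree zero whose composites in either
order are $w$. Let $D(B,w)$ be their coderived category. It is triangulated,
with $[2]=(d)$. We use the following standard facts (\cite{Pos}, \cite{BDFIK},
\cite{Dy}).

\begin{itemize}
\item $D(B,w)$ has all direct sums, and short exact sequences of factorizations
give triangles. Restriction of scalars along a graded homomorphism, always
written $\Phi$, is exact and commutes with direct sums.
\item If $X$ is free of finite rank then $\Hom(X,M)$ is the group of homotopy
classes of maps. So $X$ is compact, and $\Hom(X\otimes_BB',M)=\Hom(X,\Phi M)$
for $B\to B'$.
\item If $B$ is regular Noetherian of finite dimension, then $D(B,w)$ is the
homotopy category of factorizations by free modules.
\item If $w=\sum\lambda_jh_j$ with $(\lambda_j)$ a homogeneous regular
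sequence, then the Koszul factorization $K(\lambda;h)$ is isomorphic in
$D(B,w)$ to the module $B/(\lambda)$.
\end{itemize}

Now let $S$ be a polynomial ring with its standard grading. The objects
isomorphic to free factorizations of finite rank form a Krull--Schmidt, and so
thick, subcategory $\mf(S,w)\subset D(S,w)$. It contains the residue field,
which we denote by $k$.

The \emph{fibre} of a free factorization $M$ is
$M|_0=M\otimes_S\C\in D(\C,0)$. For any $M$ it can be computed as
$K\otimes_SM$, where $K$ is the Koszul factorization of $-w$ on the variables.
The category $D(\C,0)$ is semisimple, so on passing to cohomology we can write
\begin{equation} \label{fibre}
M|_0=\bigoplus_{i\in\{0,1\},\ j\in\Z}V_{ij}\otimes\C(j)[i].
\end{equation}
Thus $\Phi(M|_0)\in D(S,w)$ is a direct sum of objects $k(j)[i]$. When $M|_0$
is finite dimensional we put
\begin{equation} \label{charge}
Z(M)=\sum_{i,j}(-1)^i\zeta^j\dim V_{ij}\ \in\ \Z[\zeta].
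\end{equation}

The next argument is well known; compare \cite{Dy}.

\begin{lem} \label{jac}
Suppose that $w$ has an isolated critical point. Then every $M\in D(S,w)$ has a
natural split injection into an object $M'$ with a natural finite filtration by
twists of $\Phi(M|_0)$. The twists which occur do not depend on $M$.

In particular $M=0$ if $M|_0=0$, and $M\in\mf(S,w)$ if $M|_0$ is finite
dimensional, and $D(S,w)$ is compactly generated by $\mf(S,w)$.
\end{lem}

\begin{pf}
Take $M$ free, with differential $D$. The partial derivatives $\partial_iw$
form a regular sequence. Differentiating $D^2=w$ shows that $\partial_iD$ is a
null-homotopy of $\partial_iw$ on $M$, and on each of its quotients by an
ideal. So each map
$$
M/(\partial_1w,\ldots,\partial_{i-1})M\longrightarrow
M/(\partial_1w,\ldots,\partial_iw)M
$$
is the map to the cone of a zero morphism, and splits. Take
$M'=M\otimes_SS/(\partial w)$, filtered by a graded composition series of the
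Jacobian ring.
\end{pf}

The divisibility we need is a case of the index formula of \cite{Wa}. We
include a proof.

\begin{lem} \label{linear}
Let $P\to S$ be a graded surjection of polynomial rings in $n+e$ and $n$
variables, taking $F\in P_d$ to $W$, and let $M\in D(S,W)$.
\begin{itemize}
\item[(a)] $(\Phi M)|_0\cong M|_0\otimes\big(\C\oplus\C(-1)[1]\big)^{\otimes e}$.
So if $\Phi M\in\mf(P,F)$ then $M|_0$ is finite dimensional and
$Z(\Phi M)=\eps^eZ(M)$.
\item[(b)] If $\Phi M\in\mf(P,F)$ and $W$ has an isolated critical point, then
$Z(\Phi M)\in\eps^{\,e+\lceil n/2\rceil}\,\Z[\zeta]$.
\end{itemize}
\end{lem}

\begin{pf}
Choose a linear splitting $S\subset P$ and write $F-W=\sum_{j=1}^e\lambda_jh_j$,
where the linear forms $\lambda_j$ generate the kernel. For $M$ free,
$\Phi M\cong M\otimes_SK(\lambda;h)$. All the $\lambda_j$ and $h_j$ vanish at
the origin, which gives (a).

For (b), we may take $M$ free of finite rank by (a) and Lemma \ref{jac}. Then
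$C=\Hom_S(M,M)$ is a factorization of $0$. Its cohomology $H_0,H_1$ is killed
by the $\partial_iW$, so is finite dimensional. For a finitely generated graded
module $N$ put $[N]=\sum_j\dim N_j\,\tau^{-j}$, a rational function of $\tau$
with no pole at $\zeta$. If $I$ is the image of $C_0\to C_1(d)$, then
$$
[C_0]-[C_1]=[H_0]-[H_1]+(1-\tau^{-d})[I].
$$
At $\tau=\zeta$ the left side is $Z(M)\overline{Z(M)}/\eps^n$ and the right
side lies in $\Z[\zeta]$. Hence $\eps^{\lceil n/2\rceil}$ divides $Z(M)$.
\end{pf}

\section{Stability}

In this section $P$ is a polynomial ring in $N\ge d$ variables, $F$ is the sum
of their $d$th powers, and we abbreviate $D=D(P,F)$ and $\mf=\mf(P,F)$. We
quote the Fermat case of the main result of \cite{ALT}, which proves Toda's
conjecture \cite{To}.

\begin{thm}[\cite{ALT}] \label{gepner}
There is a stability condition $(Z,\PP)$ on $\mf$ with central charge
\emph{(\ref{charge})} such that $\PP(\phi)(1)=\PP(\phi+2/d)$ for all
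$\phi\in\R$.
\end{thm}

So the nonzero objects of $\PP(\phi)$, the semistable objects of phase $\phi$,
have $Z\in\R_{>0}\,e^{i\pi\phi}$. There are no nonzero maps from higher to
lower phase, $\PP(\phi)[1]=\PP(\phi+1)$, and every nonzero $X\in\mf$ has a
finite Harder--Narasimhan filtration by semistable objects of decreasing
phases. We write $\phi^+(X)$ and $\phi^-(X)$ for the extreme ones.

We have to extend this to $D$. Let $D(>\!t)$ be the smallest subcategory which
contains $\PP(\phi)$ for all $\phi>t$ and is closed under direct sums and
extensions. By \cite[Theorem A.1]{AJS}, any set of objects stable under $[1]$
generates in this way the aisle of a t-structure. Its right orthogonal
$D(\le\!t)$ is also closed under direct sums, since the generators are compact.
On $\mf$ the truncations are those given by the Harder--Narasimhan filtration
\cite[Lemma 2.1.1]{Po}. For $Y\in D$ we call
$$
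Y_{(t,t']}=\tau_{\le t'}\,\tau_{>t}\,Y
$$
a \emph{window} of $Y$. Write $\A_t\subset\mf$ and $\widehat\A_t\subset D$ for
the two hearts of phases $(t,t+1]$, so that $Y\mapsto Y_{(t,t+1]}$ is a
cohomological functor to $\widehat\A_t$. As $D$ is the ind-completion of $\mf$,
the heart $\widehat\A_t$ is the ind-completion of $\A_t$ \cite[Section 2]{AGH}.

\begin{defn}
An object of $D$ is \emph{locally finite} if each space $V_{ij}$ in its fibre
\emph{(\ref{fibre})} is finite dimensional.
\end{defn}

\begin{lem} \label{finite}
Let $Y\in D$.
\begin{itemize}
\item[(a)] If $V_{ij}=0$ for $j\ll0$, then $Y\in D(>\!t)$ for some $t$.
\item[(b)] If $Y$ is locally finite, then all its windows lie in $\mf$.
\item[(c)] If $Y\ne0$, then some window of $Y$ is nonzero.
\end{itemize}
\end{lem}

\begin{pf}
The phases of $k(j)[i]$ are those of $k$ increased by $i+2j/d$. So (a) holds
for $\Phi(Y|_0)$, and hence for $Y$ by Lemma \ref{jac}. Under the hypothesis of
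(b), only finitely many summands of $\Phi(Y|_0)$ meet any given window. So its
cohomology objects, and those of its twists, lie in $\A_t$. Since $\A_t$ is
closed in $\widehat\A_t$ under kernels, cokernels, extensions and summands,
Lemma \ref{jac} gives the same for $Y$, which proves (b).

The Koszul complex expresses $\Phi(Y|_0)$ as a finite extension of objects
$Y(-j)[j]$. If all windows of $Y$ vanish then so do those of $\Phi(Y|_0)$. It
then has no summand $k(j)[i]$, and $Y=0$ by Lemma \ref{jac}.
\end{pf}

The \emph{semistable factors} of a locally finite object are the
Harder--Narasimhan factors of its windows. Each is itself a window, and
finitely many have phase in any bounded interval. To see where they come from
we use the argument of \cite[Theorem 2.1.2]{Po}.

\begin{lem} \label{lift}
Let $P\to B$ be a graded homomorphism taking $F$ to $w$. Suppose that
\begin{equation} \label{right}
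\Phi(X\otimes_PB)\in D(>\!t)\quad\text{whenever }X\in\PP(\phi)
\text{ and }\phi>t.
\end{equation}
Then for $M\in D(B,w)$, every window of $\Phi M$ is isomorphic to $\Phi M'$ for
some $M'\in D(B,w)$. Condition \emph{(\ref{right})} holds if $B$ is a quotient
of $P$ by linear forms.
\end{lem}

\begin{pf}
Give $D(B,w)$ the t-structure whose aisle is generated by the $X\otimes_PB$,
with $X\in\PP(\phi)$ free of finite rank and $\phi>t$. The functor $\Phi$ takes
this aisle into $D(>\!t)$ by (\ref{right}), and its right orthogonal into
$D(\le\!t)$ by adjunction. So $\Phi$ commutes with truncation at every $t$.

If $B$ is a quotient by linear forms, then $\Phi(X\otimes_PB)$ is a finite
extension of objects $X(-j)[j]$ with $j\ge0$. These have phase
$\phi+j(1-2/d)\ge\phi$.
\end{pf}

Our first use of this is to identify the objects which will play the part of
free modules.

\begin{prop} \label{plane}
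Let $\Lambda\subset\C^N$ be a linear subspace of codimension $e$ on which $F$
vanishes. Then its coordinate ring $\OO_\Lambda\in\mf$ is semistable, with
$Z(\OO_\Lambda)=\eps^e$.
\end{prop}

\begin{pf}
The charge is given by Lemma \ref{linear}(a). By Lemma \ref{lift}, the
Harder--Narasimhan factors of $\OO_\Lambda$ are restricted from
$D(\OO_\Lambda,0)$, so their charges lie in $\eps^e\Z[\zeta]$. If $\Lambda=0$
these factors are sums of objects $k(j)[i]$, and it follows that $k$ is
semistable.

Otherwise take a hyperplane $\Lambda'\subset\Lambda$. By induction
$\OO_{\Lambda'}$ is semistable. Call its phase $\phi_0+\delta$, so that
$\eps^e$ is a positive multiple of $e^{i\pi\phi_0}$. Writing
$\phi^\pm=\phi^\pm(\OO_\Lambda)$, the triangle
$\OO_\Lambda(-1)\to\OO_\Lambda\to\OO_{\Lambda'}$ gives
$$
\phi^+\le\max\big(\phi^+-\tfrac2d,\ \phi_0+\delta\big),\qquad
\phi^--\tfrac2d\ge\min\big(\phi_0+\delta-1,\ \phi^-\big).
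$$
Hence $\phi_0-\delta\le\phi^-\le\phi^+\le\phi_0+\delta$. So the charges of the
factors, divided by $\eps^e$, are nonzero elements of $\Z[\zeta]$ with argument
at most $\pi\delta\le\pi/4$ in absolute value. Each has real part greater than
$\frac12$, and their sum is 1. There is therefore only one of them.
\end{pf}

We will measure mass by projecting onto lines. For locally finite $Y$ put
$$
L_t(Y)=\sum_H|Z(H)|\,\big|\sin\pi(\phi(H)-t)\big|,
$$
summed over the semistable factors $H$ of $Y$ with phase in $(t,t+2]$. The
function $\ell_t=\operatorname{Im}(e^{-i\pi t}Z)$ is additive and nonnegative
on $\A_t$, and
\begin{equation} \label{Lt}
L_t(Y)=\ell_t\big(Y_{(t,t+1]}\big)+\ell_{t+1}\big(Y_{(t+1,t+2]}\big).
\end{equation}
So $L_t$ is subadditive in triangles, by the long exact cohomology sequence.

Call $t$ a \emph{lattice phase} if $e^{i\pi t}$ is a positive multiple of an
element of $\Z[\zeta]$. There are countably many, and for each of them $\A_t$
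is Noetherian \cite[Proposition 5.0.1]{AP}. Indeed $\ell_t$ then has discrete
image, so it stabilises along any ascending chain of subobjects. After dividing
by one term, the chain lies in the factor of phase $t+1$ of the quotient, where
$|Z|$ is bounded, additive and discrete.

The following is a version, for unbounded objects, of the semicontinuity which
comes from the families of t-structures in \cite{AP}.

\begin{prop} \label{semi}
Let $s$ be an endomorphism of $Y\in D$ for which each $V_{ij}$ is a finitely
generated $\C[s]$-module. For $a\in\C$ let $Y_a$ be the cone of $s-a$. Then
each $Y_a$ is locally finite, and for any lattice phase $t$,
$$
L_t(Y_a)\le L_t(Y_0)\quad\text{for all but finitely many }a.
$$
\end{prop}

\begin{pf}
Local finiteness is clear on fibres. The category $\widehat\A_t$ is locally
Noetherian, with Noetherian objects $\A_t$. Call an object of $\widehat\A_t$
with an endomorphism $s$ \emph{finitely generated} if it is a quotient of
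$G\otimes\C[s]$ for some $G\in\A_t$. By the usual proof of Hilbert's basis
theorem, such objects are closed under subquotients and extensions. The
cohomology objects of the twists of $\Phi(Y|_0)$ are finite sums of objects
$G\otimes V_{ij}$, so are finitely generated. By the naturality in Lemma
\ref{jac}, so are the cohomology objects $H^m$ of $Y$.

Let $H$ be finitely generated by $G\subset H$, and put
$G_j=G+sG+\cdots+s^jG\in\A_t$. The maps $s\colon G_j/G_{j-1}\to G_{j+1}/G_j$ are
onto, so they are isomorphisms for $j\gg0$ because $G$ is Noetherian. For such
$j$ the map $s-a\colon H/G_j\to H/G_{j+1}$ is an isomorphism for every $a$.
Thus $s-a$ has the same kernel and cokernel on $H$ as it has as a map
$G_j\to G_{j+1}$, and
\begin{equation} \label{herb}
\ell_t\big(\coker(s-a)\big)-\ell_t\big(\ker(s-a)\big)=\ell_t(G_{j+1}/G_j)
\end{equation}
is independent of $a$. The kernels for different $a$ form a direct sum inside
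the Noetherian object $G_j$, so all but finitely many are zero.

Now $H^m(Y_a)$ is an extension of the kernel of $s-a$ on $H^{m+1}$ by its
cokernel on $H^m$. For all but finitely many $a$ the kernels on both vanish,
and then (\ref{herb}) gives
$$
\ell_t\big(H^m(Y_a)\big)=\ell_t\big(H^m/(s-a)H^m\big)
\le\ell_t\big(H^m/sH^m\big)\le\ell_t\big(H^m(Y_0)\big).
$$
Apply this to the two terms of (\ref{Lt}).
\end{pf}

Finally suppose that $Y$ is locally finite and \emph{periodic}, meaning
$Y(1)\cong Y$. Let $H_1,\ldots,H_p$ be its semistable factors with phases
$\phi_1,\ldots,\phi_p$ in $(0,2/d]$. All the others are twists of these, so
\begin{equation} \label{kappa}
L_t(Y)=\sum_{\nu=1}^p|Z(H_\nu)|\,\kappa(\phi_\nu-t),\qquad
\kappa(x)=\sum_{j=0}^{d-1}\big|\sin\pi(x+2j/d)\big|.
\end{equation}
The function $\kappa$ attains its maximum at $x=\delta$. For $d=3$ it is twice
the largest of its three terms, and $\kappa(\frac16)=2$. For $d=4$ it is
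$2|\sin\pi x|+2|\cos\pi x|$.

\section{The periodic object}

Fix $f\in A=\C[[x_1,\ldots,x_n]]$ of multiplicity $d$, whose leading form $W$
has an isolated critical point, and a reduced factorization $(\alpha,\beta)$ of
$f$ of size $\rho$. Since $f\in\m^d$, it is a finite sum of products of $d$
elements of $\m$. By polarisation we can write
$$
f=g_1^d+\cdots+g_m^d,\qquad g_j\in\m.
$$
Adding zero terms if necessary, we assume $m\ge d$. We apply the last section to
$$
P=\C[y_1,\ldots,y_n,\,y'_1,\ldots,y'_n,\,z_1,\ldots,z_m],
$$
and put $e=n+m$.

Let $u$ be a variable of degree $-1$, with $A$ in degree zero, and put
$X_i=x_i/u$. The extended Rees algebra
$$
R=A[u,X_1,\ldots,X_n]\ \subset\ \widehat A=A[u,u^{-1}]
$$
is a regular Noetherian graded ring, with
$$
R/(u)=S:=\C[X_1,\ldots,X_n],\qquad R/(X_1,\ldots,X_n)=\C[u].
$$
Choose $\eta\in\C$ with $\eta^d=-1$. For $a\in\C$ define a graded homomorphism
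\begin{equation} \label{iota}
\iota_a\colon P\to R,\qquad y_i\mapsto X_i,\quad y'_i\mapsto\eta X_i,\quad
z_j\mapsto a\,g_j/u.
\end{equation}
It takes $F$ to $a^df/u^d$. Modulo $u$ it is a linear surjection $P\to S$
taking $F$ to $a^dW$.

\begin{defn} \label{Ya}
$Y_a\in D$ is the restriction along $\iota_a$ of the factorization
$$
\widehat A^{\,\rho}\xrightarrow{\ \alpha\ }\widehat A^{\,\rho}
\xrightarrow{\ a^du^{-d}\beta\ }\widehat A^{\,\rho}(d).
$$
Replacing $a$ by a variable $s$ of degree zero, and $\widehat A$ by
$\widehat A[s]$, defines in the same way an object $Y\in D$.
\end{defn}

Multiplication by $u$ shows that $Y_a$ is periodic. Multiplication by $s$ is an
endomorphism of $Y$, and $Y_a$ is the cone of $s-a$.

\begin{lem} \label{nonzero}
$Y$ satisfies the hypothesis of Proposition \emph{\ref{semi}}, and $Y_a\ne0$
for all $a$.
\end{lem}

\begin{pf}
We compute fibres by tensoring with the Koszul factorization $K$ of $-F$, on
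which the variables of $P$ act null-homotopically. Each graded piece of
$K\otimes_PY$ is a finitely generated $A[s]$-module. The cohomology is killed
by the $X_i$, so by the $x_i=uX_i$. Each $V_{ij}$ is therefore finitely
generated over $\C[s]$.

Setting $u=1$ identifies $K\otimes_PY_a$ with a nonzero 2-periodic complex of
finite free $A$-modules. Its differential has entries in $\m$, because
$(\alpha,\beta)$ is reduced. An exact complex of this kind over a regular local
ring would be contractible, which is impossible modulo $\m$.
\end{pf}

The point of the Rees algebra is that $u$ moves phases in the right direction.
This forces the higher order terms of $f$ to disappear from the semistable
factors of $Y_a$.

\begin{prop} \label{lower}
If $a\ne0$, every semistable factor $H$ of $Y_a$ satisfies
$$
|Z(H)|\ \ge\ |\eps|^{\,e+\lceil n/2\rceil}.
$$
\end{prop}

\begin{pf}
We first check (\ref{right}) for $\iota_a\colon P\to R$. Let $X\in\PP(\phi)$ be
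free of finite rank, with $\phi>t$, and put $T=\Phi(X\otimes_PR)$. The
cohomology of $K\otimes_PX\otimes_PR$ is a finitely generated $R$-module killed
by the $X_i$, so a finitely generated $\C[u]$-module. Its degrees are bounded
above, which says that $V_{ij}=0$ for $j\ll0$. So $T\in D(>\!b)$ for some $b$,
by Lemma \ref{finite}(a). Multiplication by $u$ gives a triangle
$$
T(1)\to T\to\Phi(X\otimes_PS),
$$
whose last term lies in $D(>\!t)$ by Lemma \ref{lift}. Thus we may replace $b$
by $\min(b+2/d,\,t)$. After finitely many repetitions, $T\in D(>\!t)$.

By construction $Y_a$ is restricted from $R$. So Lemma \ref{lift} gives
$H\cong\Phi M$ for some $M\in D(R,a^df/u^d)$, which we take to be free. Then
$M/uM\in D(S,a^dW)$, and there is a triangle
$$
H(1)\xrightarrow{\ u\ }H\to\Phi(M/uM).
$$
The first map goes from higher phase to lower, so it vanishes and
$$
\Phi(M/uM)\cong H\oplus H(1)[1].
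$$
Hence $H$ is a window of $\Phi(M/uM)$. Applying Lemma \ref{lift} again, now to
the linear surjection $P\to S$, we find that $H$ is restricted from
$D(S,a^dW)$. Since $a^dW$ has an isolated critical point, Lemma \ref{linear}(b)
shows that $\eps^{\,e+\lceil n/2\rceil}$ divides $Z(H)$ in $\Z[\zeta]$. And
$Z(H)\ne0$, because $H$ is semistable.
\end{pf}

\section{Degenerating the factorization}

It remains to bound $L_t(Y_a)$ from above. At $a=0$ the map (\ref{iota})
becomes linear, and describes the subspace
$$
\Lambda=\{y'=\eta y,\ z=0\}
$$
of codimension $e$, on which $F$ vanishes. The factorization then falls apart
into free modules.

\begin{prop} \label{upper}
$L_t(Y_0)\le2\rho\,|\eps|^e\,\kappa(\delta)$ for every $t$.
\end{prop}

\begin{pf}
One of the two maps in Definition \ref{Ya} is now zero. So $Y_0$ is an
extension of $\rho$ copies of $\Phi\widehat A[1]$ by $\rho$ copies of
$\Phi\widehat A$. Here $\widehat A$ is regarded as a graded module over
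$\OO_\Lambda=\C[X_1,\ldots,X_n]$. It contains
$$
\C[x_1,\ldots,x_n][u,u^{-1}]=\bigoplus_{j\in\Z}\OO_\Lambda(j),
$$
and the inclusion induces an isomorphism on Koszul homology with respect to the
$X_i$, both sides giving $\C[u,u^{-1}]$. It is thus an isomorphism on fibres
over $\OO_\Lambda$, and so on fibres over $P$ by Lemma \ref{linear}(a). By
Lemma \ref{jac},
$$
\Phi\widehat A\ \cong\ \bigoplus_{j\in\Z}\OO_\Lambda(j)\quad\text{in }D.
$$
By Proposition \ref{plane}, this object and its shift have one semistable
factor in each period, with $|Z|=|\eps|^e$. So $L_t\le|\eps|^e\kappa(\delta)$ on
both, by (\ref{kappa}). The result follows by subadditivity.
\end{pf}

\begin{thm} \label{main}
Let $f\in\C[[x_1,\ldots,x_n]]$ have multiplicity $d\in\{3,4\}$, and let $c$ be
the codimension in $\C^n$ of the critical locus of its leading form. Then every
reduced matrix factorization of $f$ has size $\rho$ satisfying
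$$
2\rho\ge\sqrt3^{\,\lceil c/2\rceil}\quad(d=3),\qquad\qquad
2\rho\ge\sqrt2^{\,\lceil c/2\rceil}\quad(d=4).
$$
\end{thm}

\begin{pf}
On a general linear subspace of dimension $c$, the leading form has an isolated
critical point by Bertini's theorem, and the factorization remains reduced. So
we may assume that $c=n$, and use the objects of the last section.

There are only countably many lattice phases. So by Lemma \ref{nonzero} and
Proposition \ref{semi} we can fix one $a\ne0$ such that $L_t(Y_a)\le L_t(Y_0)$
for all of them. Since $Y_a$ is nonzero and periodic, Lemma \ref{finite} gives
it a semistable factor $H$ of some phase $\phi\in(0,2/d]$. Then
$t=\phi-\delta$ is a lattice phase, as $e^{i\pi t}$ is a positive multiple of
$\bar\eps\,Z(H)$. Combining Proposition \ref{lower}, formula (\ref{kappa}) and
Proposition \ref{upper},
$$
|\eps|^{\,e+\lceil n/2\rceil}\kappa(\delta)\ \le\ |Z(H)|\,\kappa(\delta)\ \le\
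L_t(Y_a)\ \le\ L_t(Y_0)\ \le\ 2\rho\,|\eps|^e\kappa(\delta).
$$
So $2\rho\ge|\eps|^{\lceil n/2\rceil}$, as required.
\end{pf}

A maximal Cohen--Macaulay module of rank $r$ over $A/f$ has at most $dr$
generators. So, for $f$ irreducible, the nonfree ones have rank at least
$\frac1{2d}|\eps|^{\lceil c/2\rceil}$.

Ungraded factorizations also arise in topology. Halperin \cite{Ha} conjectured
that if a torus of rank $n$ acts almost freely on a finite complex, then the
total Betti number is at least $2^n$. Almost freeness means that the kernel $J$
below contains forms with no common nonzero root. We obtain an exponential
bound when these forms can be taken of small degree.

\begin{cor}
Let a torus $T$ of rank $n$ act on a connected finite complex $M$, and let $J$
be the kernel of $\C[x_1,\ldots,x_n]=H^*(BT;\C)\to H^*_T(M;\C)$. If the forms
in $J$ of degree at most $3$ in the $x_i$ have no common nonzero root, then
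$\dim H^*(M;\C)\ge2^{n/4}$. If the same holds in degree at most $2$, then
$\dim H^*(M;\C)\ge3^{n/4}$.
\end{cor}

\begin{pf}
Put $d=4$ or $3$ respectively, and choose forms $q_j\in J$ of degree $d-1$ with
no common nonzero root. For general linear forms $l_j$, the form
$W=\sum l_jq_j$ has an isolated critical point, by Bertini's theorem.

Let $(\C[x]\otimes\Omega,\,\partial)$ be a relative Sullivan model of the Borel
fibration \cite{FHT}. Its reduction $(\Omega,\bar\partial)$ at $x=0$ has
cohomology $H=H^*(M;\C)$. Choose odd elements $v_j$ with $\partial v_j=q_j$,
and let $\partial'$ be the sum of $\partial$ and multiplication by
$\sum l_jv_j$. This operator is odd, though not homogeneous. It satisfies
$\partial'^{\,2}=W$, and reduces to $\bar\partial$ at $x=0$.

Write $\Omega=H\oplus C\oplus\bar\partial C$, with $\bar\partial$ injective on
$C$. In the $\m$-adic completion $\Omega[[x]]$, the submodule
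$C[[x]]+\partial'C[[x]]$ is preserved by $\partial'$. It is complementary to
$H[[x]]$, because this is so modulo $\m$. The quotient is a reduced
factorization of $W$ over $A$ of total rank $2\rho=\dim H$. Now apply Theorem
\ref{main}.
\end{pf}

We close with the limits of the method. If $W$ vanishes on a linear subspace of
dimension $n/2$, the corresponding Koszul factorization has total rank
$2^{n/2}$ but charge only $\eps^{n/2}$. So Lemma \ref{linear}(b) is sharp, and
the constant of \cite{BGS} cannot be reached by improving the divisibility. For
$d=5$ and $d\ge7$ the ring $\Z[\zeta]$ is not discrete, while for $d=6$ the
element $\eps$ is a unit. In those multiplicities a different lower bound for
the semistable factors would be needed.

\end{document}
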